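\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\D}{\mathcal{D}}

\title[Scattering for quasilinear Schr\"odinger equations]
{On large-data scattering for quasilinear Schr\"odinger equations on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a class of one-dimensional quasilinear Schr\"odinger equations which
contains the superfluid film equation. When the power nonlinearity is absent,
or is defocusing and at least quintic, we prove that every $H^\infty$ datum
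generates a global solution which is bounded, and scatters, in every Sobolev
space. No smallness, symmetry or weighted decay is assumed. For the focusing
superfluid film equation we obtain the same conclusion below sharp thresholds
determined by the ground states. The proof rests on a gauge transformation
after which the solution and its covariant derivative solve the same linear
equation, up to a lower order source.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the long-time behavior of the solutions of
\begin{equation}\label{eq}
\begin{cases}
iu_t+\frac12u_{xx}+h'(|u|^2)\big(h(|u|^2)\big)_{xx}\,u=g(|u|^2)u,\\
u(x,0)=u_0(x),
\end{cases}
\end{equation}
where $u:\R\times\R\to\mathbb C$ and $h,g$ are given real functions. The
third term contains both $u_{xx}$ and $\overline u_{xx}$, so that for large
solutions it changes the principal part of the equation. The best known
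example is the superfluid film equation (see \cite{Ku}),
\begin{equation}\label{film}
iu_t+\tfrac12u_{xx}+(|u|^2)_{xx}\,u=\lambda|u|^{2k}u.
\end{equation}

For the semilinear equation, $h=0$, the large-data theory is well understood.
For powers above the quintic one, scattering in $H^1$ was proved in \cite{Na}
in the defocusing case, and in \cite{AN,FXC} below the ground state in the
focusing case. The quintic case was settled in \cite{D1,D2}.

Much less is known when $h'\neq0$. Local well-posedness for smooth data was
obtained in \cite{Po,Co}; see \cite{KPV,MMT} for general quasilinear
equations. In \cite{CJS}, the authors studied the Cauchy problem and the
standing waves of \eqref{film}. These local theories need more derivatives
than the energy controls, so the conservation laws do not by themselves
continue a solution. Global results have been proved for small data, for
instance in \cite{AH} for the related Euler--Korteweg system in dimensions
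three and higher. The closest work is that of Ifrim and Tataru \cite{IT}, who
constructed global dispersive solutions of one-dimensional cubic quasilinear
Schr\"odinger flows for data which are small but not localized.

The problem we address is whether the semilinear large-data scattering theory
survives in the presence of the quasilinear term. We show that it does. We
know of no earlier unconditional scattering theorem for large data of
\eqref{eq} with $h'\neq0$. Set $\kappa=(h')^2$. Throughout the paper we assume
the following.

\medskip
\noindent\textbf{(H1)} \emph{The functions $h,g$ are smooth and real valued on
$[0,\infty)$, and $g(0)=0$.}
\medskip

\noindent For the scattering results we take a short-range power.

\medskip
\noindent\textbf{(H2)} \emph{$g(\rho)=\lambda\rho^k$, where
$\lambda\in\{-1,0,1\}$ and $k\geq2$ is an integer.}
\medskip

\noindent In the defocusing case we also need a sign condition.

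\medskip
\noindent\textbf{(H3)} \emph{$1+5\rho\kappa(\rho)+\rho^2\kappa'(\rho)>0$ for
all $\rho\geq0$.}
\medskip

\noindent It holds, for example, for $h(\rho)=\rho^n$, $n\in\mathbb N$, and
for $h(\rho)=\sqrt{1+\rho}$.

Under (H1) and (H2), we prove that the solution with datum
$u_0\in H^\infty(\R)$ is global, and is bounded and scatters in every
$H^n(\R)$, in each of the following situations:
\begin{enumerate}
\item[(a)] $\lambda\in\{0,1\}$, (H3) holds, and $u_0$ is arbitrary
(Theorem \ref{thm:defoc});
\item[(b)] the equation is \eqref{film} with $\lambda=-1$, $k=2$, and
$\|u_0\|_{L^2}^2<\pi\sqrt{3/8}$ (Theorem \ref{thm:quintic});
\item[(c)] the equation is \eqref{film} with $\lambda=-1$, $k\geq3$, and the
action and the amplitude of $u_0$ are smaller than those of a ground state
(Theorem \ref{thm:well}).
\end{enumerate}
The thresholds in (b) and (c) cannot be raised. We do not treat data exactly
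at the thresholds, nor well-posedness in the energy space.

Several of our tools have a history. The gauge transformation is a version of
the Hasimoto transform \cite{Ha,CSU}. Weighted derivatives were used for
Korteweg models in \cite{BDD}. The one-dimensional interaction identities are
due to \cite{PV,CGT}, and the idea of combining them with corrected densities
in a quasilinear problem is that of \cite{IT}. What is specific to
\eqref{eq} is a set of exact cancellations, which leave errors of lower
homogeneity than the quantities being estimated. This is why no smallness is
needed.

The plan of the paper is the following. Section \ref{sec:pre} contains the
quoted results and the gauge transformation. In Section \ref{sec:apriori} we
bound the $H^2$ norm in terms of the $H^1$ norm and of
$\|(|u|^2)_x\|_{L^2_{t,x}}$, and then propagate higher regularity. In Section
\ref{sec:scat} we turn these bounds into a scattering criterion and prove (a).
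Section \ref{sec:foc} deals with the ground states and proves (b) and (c).

\section{Preliminaries}\label{sec:pre}

We write $\int f$ for $\int_\R f\,dx$, $H^\infty=\bigcap_nH^n(\R)$ and
$\U(t)=e^{it\partial_x^2/2}$. The notation $A\lesssim B$, or $A=O(B)$, means
$|A|\leq CB$. For a complex function $f$ we set $q[f]=\im(\overline ff_x)$.
Given a solution $u$, let
\[
\rho=|u|^2,\qquad J=q[u],\qquad N=|u_x|^2,\qquad
m(x)=\int_{-\infty}^x\rho.
\]
Note that $\rho N=\rho_x^2/4+J^2$. Functions such as $g$ and $\kappa$ are
evaluated at $\rho$, and their primes are derivatives in $\rho$; thus
$g_x=g'\rho_x$. Equation \eqref{eq} reads
\begin{equation}\label{Phi}
iu_t+\tfrac12u_{xx}=\Phi u,\qquad \Phi=g+\Phi_0,\qquad
\Phi_0=-\kappa\rho_{xx}-\tfrac12\kappa'\rho_x^2.
\end{equation}
With $G(\rho)=\int_0^\rho g$, it conserves the mass and the energy,
\[
M(u)=\int\rho,\qquad
E(u)=\int\Big(\tfrac12N+\tfrac12\kappa\rho_x^2+G\Big).
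\]
We say that $u$ \emph{scatters in $H^\infty$} if it is global and there are
$u_\pm\in H^\infty$ such that, for every $n$,
\[
\sup_{t\in\R}\|u(t)\|_{H^n}<\infty,\qquad
\lim_{t\to\pm\infty}\|u(t)-\U(t)u_\pm\|_{H^n}=0.
\]

\subsection{Quoted results}

Besides the Strichartz and Gagliardo--Nirenberg inequalities, we use three
known results.

\begin{theorem}[\cite{Po}; see also \cite{Co,CJS}]\label{thm:local}
Assume \textnormal{(H1)}. For every $u_0\in H^\infty$ there exist $T>0$ and a
unique solution $u\in C^1([-T,T];H^\infty)$ of \eqref{eq}.
\end{theorem}

By a solution we always mean one in this class. This justifies the
integrations by parts below.

\begin{theorem}[\cite{D1,D2}]\label{thm:dodson}
Let $\lambda=\pm1$ and $M_0>0$. If $\lambda=-1$, assume that
$M_0<M_*:=\pi\sqrt{3/8}$. Then every $L^2$ solution of
$iv_t+\frac12v_{xx}=\lambda|v|^4v$ with $M(v)\leq M_0$ is global and satisfies
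$\|v\|_{L^6(\R^2)}\leq C(M_0)$.
\end{theorem}

Here $M_*$ is the mass of the semilinear ground state in our normalization.
The third result is the embedding $V^p\subset U^4$, combined with the
Strichartz estimates.

\begin{lemma}[{\cite[Section 2]{HHK}}]\label{lem:Vp}
Let $1\leq p<4$, let $I$ be an interval and let $f:I\to L^2$ be continuous.
Then
\[
\|\U(t)f(t)\|_{L^4_tL^\infty_x\cap L^6_{t,x}}\lesssim_p
\sup_I\|f\|_{L^2}+\sup_{t_0<\dots<t_l}
\Big(\sum_j\|f(t_{j+1})-f(t_j)\|_{L^2}^p\Big)^{1/p}.
\]
\end{lemma}

We shall also use the inequality
\begin{equation}\label{GN}
\|f\|_{L^\infty}^3\lesssim\|f\|_{L^1}\|f_x\|_{L^2}^2,\qquad f\geq0,
\end{equation}
which is obtained by integrating $(f^{3/2})_x$.

\subsection{Local conservation laws}

\begin{lemma}\label{lem:linear}
Let $a,V$ be real and let $f_t=\frac i2(af_x)_x+iVf+R$. Then
\begin{align*}
\partial_t|f|^2&=-(a\,q[f])_x+2\re(\overline fR),\\
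\partial_tq[f]&=-(a|f_x|^2)_x-\tfrac12a_x|f_x|^2
+\tfrac14\big(a(|f|^2)_x\big)_{xx}+V_x|f|^2
+\im(\overline Rf_x+\overline fR_x).
\end{align*}
\end{lemma}

\begin{proof}
Insert the equation in $\partial_t|f|^2=2\re(\overline ff_t)$ and in
$\partial_tq[f]=\partial_x\im(\overline ff_t)+2\im(\overline{f_t}f_x)$.
\end{proof}

Applying this to \eqref{Phi}, we obtain
\begin{equation}\label{laws}
\rho_t=-J_x,\qquad
J_t=-\big(N-\tfrac14\rho_{xx}\big)_x-\rho\Phi_x=-S_x,
\end{equation}
where
\begin{equation}\label{stress}
S=N-\tfrac14\rho_{xx}+\rho\Phi_0+\tfrac12\kappa\rho_x^2+P,
\qquad P=\rho g-G.
\end{equation}
From now on we set
\[
a=\sqrt{1+4\rho\kappa}\geq1,\qquad e=N+\kappa\rho_x^2.
\]
Then $\rho e=a^2\rho_x^2/4+J^2$, and the second law in \eqref{laws} becomes
\begin{equation}\label{Jt}
J_t=-e_x+\tfrac14a^2\rho_{xxx}+aa'\rho_x\rho_{xx}
+\tfrac14(aa')'\rho_x^3-\rho g_x.
\end{equation}

\subsection{The gauge transformation}

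Let $b=(a-1)/(2\rho)=2\kappa/(a+1)$, which is smooth up to $\rho=0$. Define
\[
\theta=-\int_{-\infty}^x\frac{2bJ}{a},\qquad w=\exp(i\theta)u,\qquad
\psi=aw_x,\qquad z=\overline w\psi.
\]
Then $q[w]=J+\rho\theta_x=J/a$. Hence
$2b\,\overline ww_x=b\rho_x-i\theta_x$, and so
$(a-1)w_x=(b\rho_x-i\theta_x)w$. Since $b+\rho b^2=\kappa$, it follows that
\begin{equation}\label{psi}
\psi=\exp(i\theta)(u_x+b\rho_xu),\qquad |\psi|^2=e,\qquad
z=\tfrac12a\rho_x+iJ.
\end{equation}

\begin{proposition}\label{prop:gauge}
There is a smooth real function $V$ such that, with
$\mathcal L=\partial_t-\frac i2\partial_xa\partial_x-iV$,
\begin{equation}\label{system}
\mathcal Lw=0,\qquad \mathcal L\psi=-ig_xw.
\end{equation}
Moreover, on the support of $u(t)$,
\begin{equation}\label{Vx}
V_x=\frac{a'}{2a^2}\,e_x-\frac{g_x}{a}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{psi}, $\exp(i\theta)u_{xx}=(\partial_x-i\theta_x)(\psi-b\rho_xw)$.
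Since $(b\rho_x+i\theta_x)\psi=2be\,w/a$, this gives
\[
\exp(i\theta)u_{xx}
=\psi_x-\Big(\frac{2be}a+(b\rho_x)_x-b^2\rho_x^2\Big)w.
\]
Therefore $\mathcal Lw=0$ with
$V=\theta_t-\Phi-be/a-\frac12(b\rho_x)_x+\frac12b^2\rho_x^2$.

Apply Lemma \ref{lem:linear} to $w$ and multiply the second identity by $a$.
As $q[w]=J/a$ and $|w_x|^2=e/a^2$, we find
\[
J_t+\frac{a'}aJJ_x=-e_x+\frac{a'}{2a}\rho_xe
+\frac a4(a\rho_x)_{xx}+a\rho V_x.
\]
Comparing with \eqref{Jt},
\[
a\rho V_x+\rho g_x=\frac{a'}{2a}
\Big(\big(\tfrac14a^2\rho_x^2+J^2\big)_x-\rho_xe\Big)
=\frac{a'}{2a}\,\rho e_x.
\]
This proves \eqref{Vx} where $\rho>0$, and by continuity on the support.

Finally, differentiating $w_t=\frac i2\psi_x+iVw$, we get
\[
\mathcal L\psi=a_tw_x-\tfrac i2a_x\psi_x+iaV_xw.
\]
We have $a_t=-a'\im(\overline w\psi_x)$,
$a_x=2a'\re(\overline w\psi)/a$, and the algebraic identity
\[
\re(\overline w\psi)\psi_x-i\im(\overline w\psi_x)\psi
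=w\re(\overline\psi\psi_x).
\]
Thus $a_tw_x-\frac i2a_x\psi_x=-ia'e_xw/(2a)$, and \eqref{Vx} yields the
second equation in \eqref{system}.
\end{proof}

In what follows $V_x$ always multiplies a function which vanishes outside the
support of $u$, so \eqref{Vx} may be used everywhere. Put
\[
q=q[\psi],\qquad D=|\psi_x|^2.
\]
Since $\overline w\psi_x=z_x-e/a$, Lemma \ref{lem:linear} gives
\begin{align}
e_t&=-(aq)_x-2g_xJ,\label{et}\\
q_t&=-(aD)_x-\tfrac12a_xD+\tfrac14(ae_x)_{xx}+V_xe
-\tfrac12(a\rho_xg_x)_x+2g_x\Big(\re z_x-\frac ea\Big).\label{qt}
\end{align}

\begin{lemma}\label{lem:alg}
The following relations hold pointwise:
\begin{gather}
|z|^2=\rho e,\qquad eD=\tfrac14e_x^2+q^2,\qquad
\rho D=|z_x-e/a|^2,\label{alg1}\\
Jq=\frac{e^2}a-e\re z_x+\frac a4\rho_xe_x,\qquad
a\rho_xq=2eJ_x-Je_x,\label{alg2}\\
a\rho_xD=\Big(\re z_x-\frac ea\Big)e_x+2J_xq,\label{alg3}\\
|z|\,(|q|+|e_x|)\lesssim e|z_x|+e^2.\label{alg4}
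\end{gather}
\end{lemma}

\begin{proof}
We have $\overline\psi\psi_x=e_x/2+iq$ and $\overline w\psi_x=z_x-e/a$. Taking
moduli gives \eqref{alg1}. The real part, the imaginary part and the modulus
of $z\,\overline\psi\psi_x=e\,\overline w\psi_x$ give \eqref{alg2} and
\eqref{alg4}. The real part of $zD=(\overline w\psi_x)(\psi\overline{\psi_x})$
gives \eqref{alg3}.
\end{proof}

\section{A priori estimates and global solutions}\label{sec:apriori}

The main estimate of the paper is the following one. If $g'(0)=0$, it does not
depend on the length of the time interval.

\begin{theorem}\label{thm:H2}
Assume \textnormal{(H1)}. Let $u$ be a solution on a compact interval $I\ni0$,
with
\[
\|u_0\|_{H^2}+\sup_I\|u(t)\|_{H^1}+\|\rho_x\|_{L^2(I\times\R)}\leq K.
\]
Suppose that $g'(0)=0$ or that $|I|\leq K$. Then
\[
\sup_I\|u(t)\|_{H^2}+\|z_x\|_{L^2(I\times\R)}+\|e_x\|_{L^2(I\times\R)}
\leq C(K,h,g).
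\]
\end{theorem}

Until the end of its proof, the constants depend only on $K,h,g$, and
$\|\cdot\|$ is the norm of $L^2(I\times\R)$. Every smooth function of $\rho$
is bounded, and
\[
|\rho_x|+|J|\lesssim|z|,\qquad
|\rho_{xx}|+|J_x|\lesssim|z_x|+|z|^2,\qquad |z|^2\lesssim e.
\]
Define the finite quantities
\[
X=1+\|z_x\|^2+\|e_x\|^2,\qquad \Lambda=1+\sup_I\|\psi_x(t)\|_{L^2}.
\]
Let $\mu(t)$, $\nu(t)$ and $\gamma(t)$ be the $L^\infty_x$ norms of $w$,
$\psi$ and $g'(\rho)$. Then $\mu+\gamma\lesssim1$ and $\nu^2\lesssim\Lambda$.
By \eqref{GN}, and since $\gamma\lesssim\mu^2$ when $g'(0)=0$,
\begin{equation}\label{munu}
\int_I(\mu^6+\gamma^3)\,dt\lesssim1,\qquad \int_I\nu^6\,dt\lesssim X.
\end{equation}
Placing one factor $\psi$ in $L^\infty_tL^2_x$ and using H\"older's inequality
in time, we deduce
\begin{equation}\label{products}
\|e^2\|\lesssim X^{1/2},\quad \|ze\|\lesssim X^{1/3},\quad
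\|z^2\|+\|\gamma e\|\lesssim X^{1/6},\quad \|\gamma z\|\lesssim1.
\end{equation}

\subsection{An approximate conservation law}

Set
\[
s=\sqrt a,\qquad c=\frac{s'}{a},\qquad p=sq+cJe.
\]
Then $\sup_I\|p(t)\|_{L^1}\lesssim\Lambda$, and \eqref{Vx} reads
$sV_x=ce_x-g_x/s$.

\begin{lemma}\label{lem:p}
We have $p_t+\mathcal S_x=\mathcal R$, where
\[
\mathcal S=s^3D-\tfrac14a(se_x)_x+caJq-\tfrac14ca^2e\rho_{xx}
\]
and
\begin{equation}\label{R}
|\mathcal R|\lesssim|z|e|z_x|+|\rho_x|\big(e^2+|z_x|+|z|^2+\gamma e\big).
\end{equation}
In particular, $\|\mathcal R\|_{L^1(I\times\R)}\lesssim X^{5/6}$.
\end{lemma}

\begin{proof}
Write
\[
p_t=sq_t-caJ_xq+cJe_t+ceJ_t-c'JJ_xe,
\]
and insert \eqref{Jt}, \eqref{et} and \eqref{qt}. The term $cee_x$ coming from
$sV_xe$ cancels the term $-cee_x$ coming from $ceJ_t$. The other principal
terms are
\begin{align*}
-s(aD)_x-\tfrac12sa_xD&=-(s^3D)_x,\\
-caJ_xq-cJ(aq)_x&=-(caJq)_x+c'a\rho_xJq,\\
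\tfrac14s(ae_x)_{xx}+\tfrac14ca^2e\rho_{xxx}
&=\tfrac14\big(a(se_x)_x+ca^2e\rho_{xx}\big)_x\\
&\qquad+\tfrac14as''\rho_x^2e_x-\tfrac14(ca^2)'e\rho_x\rho_{xx}.
\end{align*}
The exact derivatives add up to $-\mathcal S_x$. The remaining terms which do
not contain $g$ are bounded multiples of
\[
\rho_xJq,\qquad \rho_x^2e_x,\qquad e\rho_x\rho_{xx},\qquad
e\rho_x^3,\qquad eJJ_x.
\]
By \eqref{alg4}, they are $O(|z|e|z_x|+|\rho_x|e^2)$. The terms which contain
$g$ are bounded multiples of $g_xe$, $(a\rho_xg_x)_x$, $g_x\re z_x$ and
$g_xJ^2$, so they are $O\big(|\rho_x|(\gamma e+|z_x|+|z|^2)\big)$. This proves
\eqref{R}. The last assertion follows from \eqref{products}.
\end{proof}

We now let $p$ interact with the densities $e$ and $\rho$.

\begin{lemma}\label{lem:X}
$X\lesssim\Lambda$.
\end{lemma}

\begin{proof}
Let $\Omega(x)=\int_{-\infty}^xe$, a bounded function. By \eqref{et} and Lemma
\ref{lem:p},
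\[
\frac d{dt}\int\Omega p=\int(e\mathcal S-aqp)+\int\Omega\mathcal R
-2\int p(x)\Big(\int_{-\infty}^xg_xJ\Big)dx.
\]
The time integral of the last term is
$O(\Lambda\|\rho_x\|\|\gamma z\|)=O(\Lambda)$. By \eqref{alg1},
\[
e\mathcal S-aqp=\tfrac14s^3e_x^2-\tfrac14ae(se_x)_x
-\tfrac14ca^2e^2\rho_{xx}.
\]
An integration by parts gives
\[
\int(e\mathcal S-aqp)=\frac12\int s^3e_x^2
+O\Big(\int|z|e|e_x|+|z|^2e^2\Big).
\]
We integrate in time and use \eqref{products}. This yields
$\|e_x\|^2\lesssim\Lambda+X^{5/6}$.

Similarly, since $m_t=-J$,
\[
\frac d{dt}\int mp=\int(\rho\mathcal S-Jp)+\int m\mathcal R.
\]
From \eqref{alg1}, \eqref{alg2} and $\rho e-J^2=a^2\rho_x^2/4$ we get
\begin{align*}
s^3\rho D-sJq&=s^3|z_x|^2-se\re z_x-\tfrac14s^3\rho_xe_x,\\
a\rho Jq-J^2e&=\tfrac14a^2\rho_x^2e-a\rho e\re z_x
+\tfrac14a^2\rho\rho_xe_x.
\end{align*}
Recall that $\re z_x=(a\rho_x)_x/2$. Hence $\rho\mathcal S-Jp-s^3|z_x|^2$ is a
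combination of $e\rho_{xx}$, $e\rho_x^2$, $\rho_xe_x$ and $e_{xx}$, whose
coefficients are smooth functions of $\rho$. Integrating by parts,
\[
\int(\rho\mathcal S-Jp)=\int s^3|z_x|^2
+O\Big(\int|\rho_x|\big(|e_x|+|z|e\big)\Big).
\]
Thus $\|z_x\|^2\lesssim\Lambda+X^{5/6}$ as well. We have shown that
$X\lesssim\Lambda+X^{5/6}$, and Young's inequality finishes the proof.
\end{proof}

\subsection{The $H^2$ bound}

\begin{proof}[Proof of Theorem \ref{thm:H2}]
There are three steps.

\medskip\noindent
Step 1. \emph{Negligible terms.} Let
\[
Z=|\rho_x|+(1+|\psi|)|z_x|+|e_x|+e^2+|z|e+|z|^2+\gamma(e+|z|).
\]
We claim that $\|Z\|^2\lesssim\Lambda^{5/3}$. By \eqref{products} and Lemma
\ref{lem:X}, only $\psi z_x$ needs attention. Since
$\|z_x(t)\|_{L^2}\lesssim\Lambda$, \eqref{munu} gives
\[
\|\psi z_x\|^2\leq\Big(\int_I\nu^6dt\Big)^{1/3}
\Big(\int_I\|z_x(t)\|_{L^2}^3dt\Big)^{2/3}
\lesssim X^{1/3}(\Lambda X)^{2/3}\lesssim\Lambda^{5/3}.
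\]
We write $A\equiv B$ if $A-B=O(\int Z^2)$. Each of the expressions
\begin{equation}\label{negl}
\begin{gathered}
(|z_x|+|z|^2)\big(e|z_x|+e^2+|z||e_x|+|z_x|+|z|^2\big),\qquad
|z|e\,(|e_x|+|\rho_x|),\\
(|z_x|+|z|^2)\,|z|\,(|q|+|p|),\qquad
\rho_xJD,\qquad g_xq,\qquad J\mathcal R
\end{gathered}
\end{equation}
is $O(Z^2)$. For the first two this is immediate. For the third use
\eqref{alg4}; for the fourth, \eqref{alg3} and \eqref{alg4}; for the fifth,
the second identity in \eqref{alg2}; and for the last, \eqref{R}.

\medskip\noindent
Step 2. \emph{The modified energy.} Define
\[
E_2=\int\Big(aD+2cJp+\tfrac14a_xe_x\Big).
\]
We show that $dE_2/dt\equiv0$. By \eqref{system},
\begin{equation}\label{A}
\begin{split}
\frac d{dt}\int aD
&=\int\big(a_tD+2aV_xq-2g_xq-2ag_{xx}J_x\big)\\
&\equiv\int\Big(-a'J_xD+\frac{a'}ae_xq\Big).
\end{split}
\end{equation}
By Lemma \ref{lem:p},
\[
\frac d{dt}\int2cJp
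=\int2(cJ)_x\mathcal S+\int2(cJ)_t\,p+\int2cJ\mathcal R,
\]
and the last integral is negligible. In the first one we use
$(cJ)_x=cJ_x+c'\rho_xJ$ and $2cs^3=a'$, and we integrate by parts the term
containing $(se_x)_x$. In view of \eqref{negl},
\begin{equation}\label{B}
\int2(cJ)_x\mathcal S\equiv\int\Big(a'J_xD+\tfrac14a'J_{xx}e_x\Big).
\end{equation}
In the second one we use \eqref{Jt}:
\begin{equation}\label{C}
\begin{split}
\int2(cJ)_t\,p&\equiv\int2c\Big(-e_x+\tfrac14a^2\rho_{xxx}\Big)(sq+cJe)\\
&\equiv\int\Big(-\frac{a'}ae_xq+\tfrac14aa'\rho_{xxx}q\Big).
\end{split}
\end{equation}
Here the term $c^2a^2\rho_{xxx}Je$ is of the first type in \eqref{negl} after
one integration by parts. Finally, by \eqref{et},
\begin{equation}\label{Dd}
\begin{split}
\frac d{dt}\int\tfrac14a_xe_x
&=\int\Big(-\tfrac14(a'J_x)_xe_x-\tfrac14a_{xxx}\,aq
+\tfrac12a_{xx}g_xJ\Big)\\
&\equiv\int\Big(-\tfrac14a'J_{xx}e_x-\tfrac14aa'\rho_{xxx}q\Big).
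\end{split}
\end{equation}
The right-hand sides of \eqref{A}--\eqref{Dd} add up to zero.

\medskip\noindent
Step 3. \emph{Conclusion.} By the first two steps,
$|E_2(t)-E_2(0)|\lesssim\Lambda^{5/3}$. Also
\[
\Big|E_2-\int aD\Big|\lesssim\nu\Lambda\lesssim\Lambda^{3/2}.
\]
By \eqref{psi}, $|\psi_x|\lesssim|u_{xx}|+|u_x|^2$ and
$|u_{xx}|\lesssim|\psi_x|+|\psi|^2$. The first inequality bounds $\int aD$ at
$t=0$, so $\Lambda^2\lesssim1+\Lambda^{5/3}$, that is, $\Lambda\lesssim1$. The
second inequality and Lemma \ref{lem:X} complete the proof.
\end{proof}

\subsection{Higher regularity}

\begin{proposition}\label{prop:high}
Assume \textnormal{(H1)}, and let $u$ be a solution which is bounded in $H^2$
on an interval $I$. Suppose that $I$ is bounded, or that $g'(0)=0$ and
$u,u_x\in L^4(I;L^\infty)$. Then $\sup_I\|u(t)\|_{H^n}<\infty$ for every $n$.
\end{proposition}

\begin{proof}
Consider the operator $\D=s\partial_x+\frac12s_x+icJ$. Using
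\[
\big(s\partial_x+\tfrac12s_x\big)^2=\partial_xa\partial_x+\Upsilon,
\qquad \Upsilon=\tfrac12ss_{xx}+\tfrac14s_x^2,
\]
we compute
$[\mathcal L,\D]=\zeta_1\partial_x+\frac12(\zeta_1)_x+i\zeta_0$, where
\[
\zeta_1=s_t+a(cJ)_x=ac'\rho_xJ,\qquad
\zeta_0=(cJ)_t-\tfrac12s\Upsilon_x+sV_x.
\]
By \eqref{Jt} and \eqref{Vx}, the terms in $\rho_{xxx}$ and in $e_x$ cancel in
$\zeta_0$. Hence $\zeta_0$ is a combination of $JJ_x$, $\rho_x\rho_{xx}$,
$\rho_x^3$ and $g_x$, whose coefficients are smooth functions of $\rho$.

Regard $Y=(w,\psi)$ as a function with values in $\R^4$; it is bounded. Call
\emph{monomial of order $n$ and degree $d\geq1$} an expression
\[
F(Y)\,\partial_x^{j_1}Y\cdots\partial_x^{j_l}Y,\qquad
l\geq0,\quad j_i\geq1,\quad j_1+\dots+j_l\leq n,
\]
where $F$ is smooth and vanishes to order at least $d-l$ at the origin. By the
Gagliardo--Nirenberg inequality, its $L^2$ norm is
$O(\|Y\|_{L^\infty}^{d-1}\|Y\|_{H^n})$. Differentiation preserves the degree
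and raises the order by at most one.

By \eqref{psi}, $\rho_x$ and $J$ have order $0$ and degree $2$. Let $d=5$ if
$g'(0)=0$, and $d=3$ otherwise. Then
\[
\mathcal L\D^n\psi=\D^n(-ig_xw)
+\sum_{j=0}^{n-1}\D^j[\mathcal L,\D]\D^{n-1-j}\psi
\]
is a sum of monomials of order $n$ and degree $d$. Since
$\mathcal L-\partial_t$ is skew-symmetric,
\[
\Big|\frac d{dt}\|\D^n\psi\|_{L^2}^2\Big|
\lesssim\|Y\|_{L^\infty}^{d-1}\|Y\|_{H^n}\|\D^n\psi\|_{L^2}.
\]
Both $\partial_x^nw$ and $\D^n\psi-s^n\partial_x^n\psi$ are sums of monomials
of order $n-1$. Thus
$\|Y\|_{H^n}\lesssim\|\D^n\psi\|_{L^2}+\|Y\|_{H^{n-1}}$. Our hypotheses give
$\|Y\|_{L^\infty}^{d-1}\in L^1(I)$, so Gronwall's inequality and induction on
$n$ bound $Y$ in every $H^n$. The same then holds for $u=\exp(-i\theta)w$,
because $\theta_x$ is a smooth function of $Y$.
\end{proof}

\begin{corollary}\label{cor:global}
Assume \textnormal{(H1)}. A maximal solution which is bounded in $H^1$ is
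global.
\end{corollary}

\begin{proof}
On a bounded time interval, the $H^1$ bound controls $\|\rho_x\|_{L^2_{t,x}}$.
Theorem \ref{thm:H2} and Proposition \ref{prop:high} then bound $u$, and hence
$u_t$, in every $H^n$. At a finite endpoint of the lifespan, $u(t)$ would
therefore converge in $H^\infty$, and Theorem \ref{thm:local} would extend the
solution.
\end{proof}

\section{Scattering}\label{sec:scat}

This section reduces scattering to a single space-time bound.

\begin{theorem}[Scattering criterion]\label{thm:crit}
Assume \textnormal{(H1)} and \textnormal{(H2)}. If $k=2$ and $\lambda=-1$,
assume also that $M(u_0)<M_*$. Let $u$ be a global solution which is bounded
in $H^1$ and satisfies $\rho_x\in L^2(\R^2)$. Then $u$ scatters in $H^\infty$.
\end{theorem}

Let $u$ be as in the statement; constants may now depend on $u$. By Theorem
\ref{thm:H2} and \eqref{munu},
\begin{equation}\label{known}
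u\in L^\infty_tH^2_x\cap L^6_tL^\infty_x,\qquad
\rho_x,\ \rho_{xx},\ J_x,\ N_x,\ \Phi_0,\ \Phi\in L^2(\R^2).
\end{equation}

\subsection{Interaction with free waves}

\begin{lemma}\label{lem:bil}
Let $L\geq1$ and $v=\U(t)v_0$, where $\|v_0\|_{L^2}\leq1$ and $\widehat v_0$
is supported in $[-2L,2L]$. Then
\[
\|(u\overline v)_x\|_{L^2(\R^2)}+\|(u_x\overline v)_x\|_{L^2(\R^2)}
\lesssim L^{1/2}.
\]
\end{lemma}

\begin{proof}
Suppose that a function $f$ satisfies
\[
\partial_t|f|^2+q[f]_x=\alpha,\qquad
\partial_tq[f]+\big(|f_x|^2-\tfrac14(|f|^2)_{xx}\big)_x=\beta.
\]
Let $m_v=\int_{-\infty}^x|v|^2$ and $j_v=\int_{-\infty}^xq[v]$. Lemma
\ref{lem:linear} for $v$ and an integration by parts give the bilinear virial
identity of \cite{PV}, with sources:
\begin{equation}\label{bilid}
\frac d{dt}\int\big(m_v\,q[f]-j_v|f|^2\big)
=\int|(f\overline v)_x|^2+\int(m_v\beta-j_v\alpha).
\end{equation}
By Bernstein's inequality, the $L^4_tL^\infty_x$ Strichartz estimate, and
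\eqref{bilid} with $f=v$,
\begin{equation}\label{vb}
|m_v|+|j_v|+|v|^2+\||v|^2\|_{L^2_tL^\infty_x}
+\|q[v]\|_{L^2_tL^\infty_x}+\|(|v|^2)_x\|_{L^2(\R^2)}\lesssim L.
\end{equation}

We claim that for $f=u$ and for $f=u_x$ we can write
\begin{equation}\label{decomp}
\alpha=A_1+(\Phi B_1)_x,\qquad
\beta=A_2+(A_3+\Phi B_2)_x+(B_3)_{xx},
\end{equation}
with $A_j\in L^1(\R^2)$, $B_1,B_2\in L^\infty_tL^2_x$ and $B_3\in L^2(\R^2)$.
For $f=u$ we have $\alpha=0$ and $\beta=\rho_x\Phi-(\rho\Phi)_x$. For $f=u_x$,
Lemma \ref{lem:linear} with $R=-i\Phi_xu$ gives
\begin{align*}
\alpha&=-2J\Phi_x=2J_x\Phi-2(J\Phi)_x,\\
\beta&=-3N\Phi_x+\tfrac12(\Phi_x\rho_{xx}-\Phi_{xx}\rho_x)\\
&=3N_x\Phi+\big(\tfrac32\Phi\rho_{xx}-3N\Phi\big)_x
-\tfrac12(\Phi\rho_x)_{xx}-\Phi\rho_{xxx}.
\end{align*}
As $\rho_x$ is bounded,
$\Phi_x+\kappa\rho_{xxx}=O\big(|\rho_x|(1+|\rho_{xx}|)\big)$. Hence
\[
\Phi\rho_{xxx}=\big(\Phi\rho_{xx}+\tfrac12\kappa\rho_{xx}^2\big)_x
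+O(\rho_x^2+\rho_{xx}^2).
\]
The claim now follows from \eqref{known}.

Insert \eqref{decomp} in \eqref{bilid}, move the derivatives onto $m_v$ and
$j_v$, and integrate in time. By \eqref{vb}, both the source terms and the
boundary terms are $O(L)$.
\end{proof}

\subsection{Proof of the criterion}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
By time reversal it suffices to consider $t\geq0$. Set
\[
\Xi(t)=-i\int_0^t\U(-t')(\Phi_0u)(t')\,dt',\qquad
\varpi(t_1,t_2)=\int_{t_1}^{t_2}\!\!\int(\rho_x^2+\Phi_0^2)\,dt.
\]
The function $\varpi$ is bounded, and additive over adjacent intervals.

\medskip\noindent
Step 1. \emph{We have}
\begin{equation}\label{incr}
\|\Xi(t_2)-\Xi(t_1)\|_{H^{1/4}}\lesssim\varpi(t_1,t_2)^{1/2}.
\end{equation}
In this step double integrals are over $(t_1,t_2)\times\R$. Let $v$ be as in
Lemma \ref{lem:bil}. Since $\Phi_0=-(\kappa\rho_x)_x+\frac12\kappa'\rho_x^2$,
an integration by parts, that lemma and the bound $|v|\lesssim L^{1/2}$ give
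\[
\Big|\iint\Phi_0u\overline v\Big|+\Big|\iint\Phi_0u_x\overline v\Big|
\lesssim L^{1/2}\varpi^{1/2}.
\]
With $L=1$, the first term controls the frequencies $|\xi|\leq2$ of
$\Xi(t_2)-\Xi(t_1)$. Moreover,
\[
\Big|\iint\Phi_0u\,\overline{v_x}\Big|
\leq\Big|\iint\Phi_0(u\overline v)_x\Big|
+\Big|\iint\Phi_0u_x\overline v\Big|\lesssim L^{1/2}\varpi^{1/2}.
\]
By duality, the part of $\Xi(t_2)-\Xi(t_1)$ with $L\leq|\xi|\leq2L$ has $L^2$
norm $O(L^{-1/2}\varpi^{1/2})$. Summing over dyadic $L$, we obtain
\eqref{incr}.

\medskip\noindent
Step 2. \emph{We have $u\in L^4_tL^\infty_x$.} For $t\geq T$,
\[
u(t)=\U(t-T)u(T)-i\int_T^t\U(t-t')(gu)(t')\,dt'+\mathcal E_T(t),
\]
where $\mathcal E_T(t)=\U(t)(\Xi(t)-\Xi(T))$. By \eqref{incr} and Lemma
\ref{lem:Vp} with $p=2$, the norm $\delta_T$ of $\mathcal E_T$ in
$L^4_tL^\infty_x\cap L^6_{t,x}$ over $[T,\infty)$ is finite, and tends to $0$
as $T\to\infty$. If $k\geq3$ or $\lambda=0$, then $gu\in L^1_tL^2_x$ by
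\eqref{known}, and the Strichartz estimates finish this step.

Let $k=2$ and $\lambda=\pm1$. Let $\tilde u$ solve the semilinear quintic
equation with $\tilde u(T)=u(T)$, and fix a small absolute constant
$\epsilon$. By Theorem \ref{thm:dodson} we can split $[T,\infty)$ into
consecutive intervals $I_1,\dots,I_l$, with $l$ independent of $T$, on which
$\|\tilde u\|_{L^6(I_j\times\R)}\leq\epsilon$. The numbers
$y_j=\|u-\tilde u\|_{L^6(I_j\times\R)}$ satisfy
\[
y_j\leq\delta_T+C\sum_{i\leq j}(\epsilon^4+y_i^4)y_i,
\]
and the same holds when $I_j$ is replaced by any initial subinterval. For
large $T$, a continuity argument and induction on $j$ give
$y_j\leq C_l\delta_T$. Therefore $gu\in L^{6/5}_{t,x}$, and we conclude again
by the Strichartz estimates.

\medskip\noindent
Step 3. \emph{Conclusion.} Since
$\|gu\|_{H^2}\lesssim\|u\|_{L^\infty}^4$, Step 2 gives $gu\in L^1_tH^2_x$. Add
$\int_{t_1}^{t_2}\|gu\|_{H^2}dt$ to $\varpi$, which remains bounded and
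additive. Then $f(t)=\U(-t)u(t)$ satisfies
\[
\|f(t_2)-f(t_1)\|_{H^{1/4}}\lesssim\varpi(t_1,t_2)^{1/2}.
\]
In particular, $f(t)$ converges in $L^2$ as $t\to\infty$. Interpolating with
the $H^2$ bound,
\[
\|f(t_2)-f(t_1)\|_{H^1}\lesssim\varpi(t_1,t_2)^{2/7}.
\]
Lemma \ref{lem:Vp}, applied to $f_x$ with $p=7/2$, shows that
$u_x\in L^4_tL^\infty_x$. By Proposition \ref{prop:high}, $f$ is bounded in
every $H^n$. By interpolation it converges in every $H^n$.
\end{proof}

\subsection{The defocusing case}

The functional $\mathcal M_0=\int mJ$ is bounded as long as $u$ is bounded in
$H^1$. By \eqref{laws} and \eqref{stress},
\begin{equation}\label{M0}
\frac{d\mathcal M_0}{dt}=\int(\rho S-J^2)
=\frac12\int\big(1+5\rho\kappa+\rho^2\kappa'\big)\rho_x^2+\int\rho P.
\end{equation}

\begin{theorem}[Large-data scattering]\label{thm:defoc}
Assume \textnormal{(H1)--(H3)} with $\lambda\in\{0,1\}$. Then for every
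$u_0\in H^\infty$ the solution of \eqref{eq} is global and scatters in
$H^\infty$.
\end{theorem}

\begin{proof}
The mass and the energy bound the $H^1$ norm, so $u$ is global by Corollary
\ref{cor:global}. Since $\rho$ is bounded and $P\geq0$, (H3) and \eqref{M0}
give $\rho_x\in L^2(\R^2)$. Theorem \ref{thm:crit} applies.
\end{proof}

\section{Ground states and sharp thresholds}\label{sec:foc}

We now take \eqref{film} with $\lambda=-1$ and $k\geq2$. Here
\[
\kappa=1,\qquad P=-\frac k{k+1}\rho^{k+1},\qquad
S=N-\tfrac14\rho_{xx}-\rho\rho_{xx}+\tfrac12\rho_x^2+P.
\]

\subsection{Ground states}

For $\omega>0$ define the action $\mathcal I_\omega=E+\omega M$, and let
\[
F_\omega(r)=\omega r^2-\frac{r^{2k+2}}{k+1},\qquad
r_\omega=\big((k+1)\omega\big)^{1/(2k)}.
\]
Thus $F_\omega\geq0$ on $[0,r_\omega]$. For $r=|u|$,
\begin{equation}\label{action}
\mathcal I_\omega(u)\geq\mathcal I_\omega(r)
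=\int\Big(\tfrac12(1+4r^2)r_x^2+F_\omega(r)\Big).
\end{equation}
The \emph{ground state} $\phi_\omega$ is the positive, even and decaying
solution of the Euler--Lagrange equation of this functional. It is obtained by
quadrature from
\[
\tfrac12(1+4\phi^2)\phi_x^2=F_\omega(\phi),\qquad \phi(0)=r_\omega.
\]
It belongs to $H^\infty$, and $e^{i\omega t}\phi_\omega$ is a solution of
\eqref{film} which does not scatter. Its action is
\[
d(\omega)=\mathcal I_\omega(\phi_\omega)
=2\int_0^{r_\omega}\sqrt{2(1+4r^2)F_\omega(r)}\,dr.
\]
Let $0\leq\epsilon<1$, and let $0\leq r\in H^1$ satisfy
$\|r\|_{L^\infty}=r_\omega$. The inequality between the arithmetic and
geometric means gives
\begin{equation}\label{barrier}
\int\Big(\frac{1-\epsilon}2(1+4r^2)r_x^2+F_\omega(r)\Big)
\geq\sqrt{1-\epsilon}\;d(\omega).
\end{equation}

\subsection{The quintic case}

\begin{theorem}\label{thm:quintic}
Let $k=2$ and $\lambda=-1$. If $u_0\in H^\infty$ and
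$M(u_0)<M_*=\pi\sqrt{3/8}$, then the solution of \eqref{film} is global and
scatters in $H^\infty$. For every mass larger than $M_*$ there is a solution
which does not scatter.
\end{theorem}

The proof uses a trigonometric weight in the cumulative mass $m$. This
coordinate was used for Gagliardo--Nirenberg inequalities in \cite{BL}, and
for virial identities for the critical gKdV equation in \cite{ZLL}.

\begin{proof}
By \eqref{GN}, $\int\rho^3\lesssim\|\rho_x\|_{L^2}^{4/3}$ at fixed mass. Hence
the energy bounds the $H^1$ norm, and $u$ is global.

Write $M=M(u_0)$ and choose $\ell$ with $\sqrt{8/3}<\ell<\pi/M$. For
$0\leq m\leq M$ set
\[
\vartheta=\ell m+\frac{\pi-\ell M}2,\qquad
\sigma=\frac1{\sin\vartheta},\qquad \tau=\ell\cot\vartheta.
\]
These functions are bounded, $\sigma\geq1$, and
\[
\frac{d\sigma}{dm}=-\tau\sigma,\qquad
\frac{d(\tau\sigma)}{dm}=-(2\tau^2+\ell^2)\sigma.
\]
Let $\Gamma$ be a primitive of $\sigma$. The bounded functional
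$\mathcal M=\int\Gamma(m)J$ satisfies
\[
\frac{d\mathcal M}{dt}=\int\sigma(\rho S-J^2)
=\int\sigma\Big(\frac{1+5\rho}2\rho_x^2
-\tau\Big(\frac{\rho^2}4+\rho^3\Big)\rho_x-\frac23\rho^4\Big).
\]
We add $-\frac14\big(\tau\sigma(\rho^3+\rho^4)\big)_x$ to the integrand and
complete the squares:
\begin{multline*}
\frac{d\mathcal M}{dt}=\int\sigma\Big(\frac12(\rho_x-\tau\rho^2)^2
+\Big(\frac{\ell^2}4-\frac23\Big)\rho^4\Big)\\
+\int\sigma\rho\Big(\frac12\rho_x^2+\frac12(2\rho_x-\tau\rho^2)^2
+\frac{\ell^2}4\rho^4\Big).
\end{multline*}
Since $\ell^2>8/3$ and $\tau$ is bounded, the first integral controls
$\int\rho_x^2$. Thus $\rho_x\in L^2(\R^2)$, and Theorem \ref{thm:crit}
applies.

For the last assertion, the quadrature for $\phi_\omega$ gives
\[
M(\phi_\omega)=\sqrt{\frac32}\int_0^{\pi/2}
\sqrt{1+4\sqrt{3\omega}\,\sin y}\;dy.
\]
As $\omega$ runs over $(0,\infty)$, this takes every value in $(M_*,\infty)$.
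\end{proof}

\subsection{Higher powers}

\begin{theorem}[Scattering below the ground state]\label{thm:well}
Let $k\geq3$ and $\lambda=-1$. Assume that $u_0\in H^\infty$ satisfies, for
some $\omega>0$,
\begin{equation}\label{well}
\mathcal I_\omega(u_0)<\mathcal I_\omega(\phi_\omega),\qquad
\|u_0\|_{L^\infty}<\|\phi_\omega\|_{L^\infty}.
\end{equation}
Then the solution of \eqref{film} is global and scatters in $H^\infty$.
\end{theorem}

By \eqref{action}, \eqref{barrier} with $\epsilon=0$, and continuity in time,
\eqref{well} persists along the flow. Then $F_\omega(|u|)\geq0$, so $u$ is
bounded in $H^1$ and is global. It remains to prove that
$\rho_x\in L^2(\R^2)$. As in \cite{DM}, we combine a variational inequality
with an interaction functional of large radius.

Write $r=|u|$ and $M=M(u_0)$. Fix $\epsilon\in(0,1/2]$ with
$\mathcal I_\omega(u_0)<\sqrt{1-\epsilon}\,d(\omega)$, and define
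\[
\mathcal V[r]=(1-\epsilon)\Big(r_x^2+\tfrac32\big((r^2)_x\big)^2\Big)
-\frac k{k+1}r^{2k+2}.
\]

\begin{lemma}\label{lem:interval}
There exist $C,\eta>0$ such that, for every time and every bounded interval
$(x_1,x_2)$,
\begin{enumerate}
\item[(i)] $\int_{x_1}^{x_2}\mathcal V[r]\,dx\geq-C\big(\rho(x_1)+\rho(x_2)\big)$;
\item[(ii)] $\int_{x_1}^{x_2}\mathcal V[r]\,dx\geq-C\rho(x_1)^3$, provided that
$\|\rho\|_{L^\infty}\leq\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that $\int\mathcal V[f]\geq0$ whenever $0\leq f\in H^1$,
$\|f\|_{L^\infty}<r_\omega$ and
$\mathcal I_\omega(f)<\sqrt{1-\epsilon}\,d(\omega)$. Let $\chi(y)$ be the
left-hand side of \eqref{barrier} evaluated at $y^{1/2}f(yx)$, that is,
\[
\chi(y)=\frac{1-\epsilon}2\Big(y^2\int f_x^2+y^3\int\big((f^2)_x\big)^2\Big)
+\omega\int f^2-\frac{y^k}{k+1}\int f^{2k+2}.
\]
Then $\chi'(1)=\int\mathcal V[f]$, and $y^{1-k}\chi'(y)$ is non-increasing
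because $k\geq3$. If $\chi'(1)<0$, it follows that
$\chi(y)\leq\chi(1)<\sqrt{1-\epsilon}\,d(\omega)$ for all $y\geq1$. This
contradicts \eqref{barrier} at $y=r_\omega^2/\|f\|_{L^\infty}^2$.

To prove (i), let $f=r$ on $[x_1,x_2]$, and extend $f$ linearly to zero over
the two adjacent unit intervals. Put $B=\rho(x_1)+\rho(x_2)$. The two new
pieces contribute $O(B)$ to $\mathcal I_\omega(f)$ and to $\int\mathcal V[f]$.
As the integrand in \eqref{action} is non-negative,
$\mathcal I_\omega(f)\leq\mathcal I_\omega(u_0)+CB$. If $B$ is below a small
fixed constant, the preceding paragraph applies and gives (i). Otherwise (i)
follows from the uniform bound on $\int\rho^{k+1}$.

To prove (ii), let $\eta\leq1$ and take all integrals over $(x_1,x_2)$. Then
\[
\int\rho^4\leq M\sup_{[x_1,x_2]}\rho^3
\leq M\rho(x_1)^3+6M\eta^{1/2}\Big(\int\rho^4\Big)^{1/2}
\Big(\int r_x^2\Big)^{1/2}.
\]
Hence $\int\rho^{k+1}\leq\int\rho^4\leq2M\rho(x_1)^3+36M^2\eta\int r_x^2$. It
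suffices to take $36M^2\eta\leq1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:well}]
By \eqref{GN}, $\int\rho^4\lesssim\int\rho_x^2$. After decreasing $\eta$,
\eqref{M0} therefore gives
\begin{equation}\label{M0b}
\frac{d\mathcal M_0}{dt}\geq\frac14\int\rho_x^2
\quad\text{if }\|\rho\|_{L^\infty}\leq\eta,\qquad
\frac{d\mathcal M_0}{dt}\geq-C\quad\text{always}.
\end{equation}
For $R\geq1$ let $K_R(x)=\exp(-|x|/R)$ and $\varphi_R(x)=\int_0^xK_R$. Set
\[
W=K_R*\rho,\qquad \varrho=\frac W{2R},\qquad
\mathcal M_R=\iint\varphi_R(x-y)\rho(y)J(x)\,dx\,dy.
\]
For fixed $R$ the functional $\mathcal M_R$ is bounded. Moreover
\[
\varrho-R^2\varrho_{xx}=\rho,\qquad \int\varrho=M,\qquad
|W_x|\leq2\varrho\leq\frac MR.
\]
The constants below do not depend on $R$.

By \eqref{laws},
\[
\frac{d\mathcal M_R}{dt}
=\iint K_R(x-y)\big(\rho(y)S(x)-J(y)J(x)\big)\,dx\,dy.
\]
Almost everywhere $N=r_x^2+J^2/\rho$, where the quotient is taken to be $0$ on
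$\{\rho=0\}$. Symmetrizing in $x$ and $y$, we see that the contribution of
$\rho(y)J(x)^2/\rho(x)-J(y)J(x)$ is non-negative. Therefore
\[
\frac{d\mathcal M_R}{dt}\geq\int W\Big(r_x^2+\tfrac32\rho_x^2+P\Big)
+\frac14\int W_x\rho_x-\frac12\int W_{xx}\rho^2.
\]
The last term equals $R^{-1}\int(\rho^3-\varrho\rho^2)$. It is non-negative,
because $\|\varrho\|_{L^3}\leq\|\rho\|_{L^3}$. Also
$\int W_x\rho_x\geq2R\int\varrho_x^2$. Thus
\begin{equation}\label{MR}
\frac{d\mathcal M_R}{dt}\geq\int W\mathcal V[r]+\epsilon\int Wr_x^2
+\frac R2\int\varrho_x^2.
\end{equation}

The function $W$ is smooth and tends to zero at infinity. By Sard's theorem,
for almost every $y>0$ the set $\{W>y\}$ is a finite union of bounded
intervals. Apply Lemma \ref{lem:interval} on each of them and integrate in
$y$. The coarea formula gives
\begin{align}
\int W\mathcal V[r]&\geq-C\int|W_x|\rho\geq-\frac CR,\label{c1}\\
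\int W\mathcal V[r]&\geq-C\int|W_x|\rho^3\geq-C\int\varrho\rho^3
\qquad\text{if }\|\rho\|_{L^\infty}\leq\eta.\label{c2}
\end{align}

Suppose first that $\|\rho(t)\|_{L^\infty}\leq\eta$. By \eqref{GN} and Young's
inequality,
\[
C\int\varrho\rho^3\leq C'\|\varrho_x\|_{L^2}^{2/3}\|\rho_x\|_{L^2}^{4/3}
\leq\frac R2\int\varrho_x^2+\frac{C''}{\sqrt R}\int\rho_x^2.
\]
Together with \eqref{MR} and \eqref{c2}, this gives
\begin{equation}\label{small}
\frac{d\mathcal M_R}{dt}\geq-\frac C{\sqrt R}\int\rho_x^2.
\end{equation}

Suppose next that $\rho(t,x_0)>\eta$ for some $x_0$. The $H^1$ bound gives a
positive lower bound for the mass in $[x_0-1,x_0+1]$. Hence $W$ has a positive
lower bound, independent of $t$ and $R$, on the interval
$|x-x_0|\leq4M/\eta$. That interval contains a point where $\rho\leq\eta/4$,
so the integral of $r_x^2$ over it also has a positive lower bound. By
\eqref{MR} and \eqref{c1}, there is $c_0>0$, independent of $t$ and $R$, such
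that
\begin{equation}\label{large}
\frac{d\mathcal M_R}{dt}\geq c_0-\frac CR.
\end{equation}

Choose $\delta>0$ small in terms of $c_0$, and then $R$ large in terms of
$\delta$. Since $\int\rho_x^2$ is bounded, \eqref{M0b}, \eqref{small} and
\eqref{large} give a constant $c_1>0$ such that, at all times,
\[
\frac d{dt}\big(\mathcal M_R+\delta\mathcal M_0\big)\geq c_1\int\rho_x^2.
\]
Hence $\rho_x\in L^2(\R^2)$, and Theorem \ref{thm:crit} completes the proof.
\end{proof}

\begin{remark}
The ground state $\phi_\omega$ satisfies \eqref{well} with equalities and does
not scatter. It lies on the boundary of the set defined by \eqref{well}: the
data $y\phi_\omega$ belong to this set for $y<1$ close to $1$. Indeed,
$\mathcal I_\omega(y\phi_\omega)$ has the form $Ay^2+By^4-Cy^{2k+2}$ with
$A,B,C>0$, so its only positive critical point, $y=1$, is a strict maximum. In
this sense Theorem \ref{thm:well} is sharp.
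\end{remark}

\end{document}
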